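# A Bayesian approach to non-abelian ferromagnets: correlation inequalities and long-range order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ferromagnets whose spins take values in an arbitrary closed subgroup $G$ of $U(N)$, the lattice principal chiral models. For groups such as $SU(N)$, the classical proof of order at low temperature uses reflection positivity and does not apply to general inhomogeneous couplings. We regard the Gibbs weight as the covariance kernel of a family of Gaussian likelihood ratios, which links the ferromagnet to a Bayesian estimation problem. This yields a correlation inequality, valid for every group and every finite graph: the pure ferromagnet is at least as ordered as the model on the Gaussian Nishimori line with the same mean couplings. We deduce that on $\mathbb Z^d$, $d\ge3$, the normalized two-point function is at least $1-C_dN/\beta$ for all nonnegative couplings that are at least $\beta$ between nearest neighbors. The order $N/\beta$ is optimal. We also prove order on all supercritical percolation clusters in $d\geq 3$, on graphs with exponential intersection tails, and for inhomogeneous long-range couplings in one and two dimensions.

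**Keywords:** continuous symmetry breaking · principal chiral model · positive definite kernel · Bayesian inference · Nishimori line · group synchronization

## 1 Introduction

A short-range spin system cannot break a compact continuous symmetry at positive temperature in dimension one or two (Mermin and Wagner, 1966). In higher dimensions one expects every sufficiently cold ferromagnet to do so, whatever its microscopic details. In particular, order should survive if some bonds are strengthened, if new ferromagnetic bonds are added, or if the lattice is diluted while remaining well connected.

For abelian symmetry this picture is well established. The inequalities of Ginibre (1970) make the correlations of the XY model monotone in the couplings, and there are several flexible proofs of order (Fröhlich and Spencer, 1982; Kennedy and King, 1986). Order persists on every supercritical percolation cluster (Dario and Garban, 2023). For non-abelian symmetry no such monotonicity is available in general, and the search for robust proofs of symmetry breaking is a long-standing problem (see Biskup, 2009, Section 8).

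Our goal is to settle this problem for spins with values in an arbitrary compact matrix group. The tool is statistical. We show that any estimator which recovers relative group elements from noisy measurements gives a lower bound on the correlations of the ferromagnet without disorder.

### Reflection positivity, its limitations and other routes

Let $G$ be a closed subgroup of $U(N)$ and let $V$ be a finite set. Given couplings $J_e\ge0$ on the pairs $e=\{u,v\}$ of distinct vertices, a configuration $h\in G^V$ has weight $e^{H_J(h)}$ relative to Haar measure, where
$$
H_J(h)=\sum_{e=\{u,v\}}J_e\operatorname{Re}\operatorname{tr}(h_u^*h_v). \tag{1.1}
$$
The groups $U(1)$ and $SU(2)$ give the XY and $O(4)$ models. We are mainly interested in the general case, which includes $U(N)$, $SU(N)$ and $SO(N)$ for all $N$.

For constant nearest-neighbor couplings on a torus of dimension $d\ge3$, long-range order follows from the infrared bound of Fröhlich, Simon and Spencer (1976). Certain long-range couplings are covered by Fröhlich et al. (1978). These proofs need exact reflection symmetries, which are lost on changing a single coupling. The renormalization program begun by Balaban (1995) avoids reflections, but concerns vector models.

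A different route was opened by Abbe et al. (2018), who solved a group synchronization problem on $\mathbb Z^3$ by averaging over the unpredictable paths of Benjamini, Pemantle and Peres (1998). Garban and Spencer (2022) turned this into a proof of long-range order for $G$-valued spins in a special quenched disorder, that of the Nishimori (1981) line. For $G=U(1)$ the disorder can then be removed by an inequality of Messager, Miracle-Solé and Pfister (1978), but for non-abelian groups it remains in the statement. In their concluding remarks, Garban and Spencer note that order with inhomogeneous elliptic couplings is unknown for the $O(n)$ models with $n\geq 3$, and they ask whether their approach can reach the models without disorder.

The recent results we know of leave the group-valued problem open. Disertori and Mihailescu (2026) treat the XY model on random geometric graphs, and Garban and de Montgolfier (2026) treat easy-plane Heisenberg models; in both cases the broken symmetry is abelian. The preprint arXiv:2612.23527 allows couplings with small relative fluctuations in the quantum spin-$\frac12$ antiferromagnet.

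Our main contribution is an inequality that removes the disorder for every compact matrix group. It reduces long-range order to a question about random paths in which the group appears only through $N$.

### Basic facts on positive definite kernels and notation

We write $a\cdot b$ for Euclidean inner products, and regard $\mathbb C^{N\times N}$ as a real Euclidean space with $A\cdot B=\operatorname{Re}\operatorname{tr}(A^*B)$. A standard Gaussian matrix $Z$ thus satisfies $\mathbb E ZZ^*=\mathbb E Z^*Z=2NI$. Haar measures have mass one, and distances and diameters in $\mathbb Z^d$ refer to the maximum norm.

A continuous real function $W$ on a compact group $\Gamma$ is *positive definite* if the kernel $W(g'g^{-1})$ is symmetric and positive semidefinite. By Schur's theorem, products and exponentials of positive semidefinite kernels are positive semidefinite. We call $W$ an *admissible weight* if it is positive definite, nonnegative and not identically zero.

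Let $\nu$ be the standard Gaussian measure on $\mathbb R^m$, and let $L_a(z)=\exp(a\cdot z-|a|^2/2)$ be the likelihood ratio of a shift by $a$. Since $L_aL_b=e^{a\cdot b}L_{a+b}$, for bounded measurable $F$ and $Z\sim\nu$ we have
$$
\int L_aL_bF\,d\nu=e^{a\cdot b}\,\mathbb E F(Z+a+b). \tag{1.2}
$$
In particular, the process $(L_a)$ has second-moment kernel $e^{a\cdot b}$, and Loève's isometry identifies its closed span with the reproducing kernel Hilbert space of that kernel. Parzen (1959) used this identification to study the estimation bounds of Barankin (1949). We use it in the opposite direction, passing from an estimator to information about the kernel.

### Organization of the article

Section 2 introduces the two models and compares them. Section 3 contains the results on long-range order, and Section 4 discusses their scope. The proofs are given in Appendices A and B.

## 2 A Bayesian comparison principle for group-valued spin models

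The starting point is that (1.1) is an inner product between two configurations. Orient each pair arbitrarily and set
$$
s(g)=\big(\sqrt{J_e}\,g_u^*g_v\big)_{e=(u,v)},\qquad g\in G^V. \tag{2.1}
$$
Cyclicity of the trace gives $s(g)\cdot s(g')=H_J(g'g^{-1})$. Hence the Gibbs weight is the kernel in (1.2), restricted to the shifts $s(g)$.

### 2.1 The ferromagnetic model

We allow an admissible weight $W$ on $G^V$, and a set $V_0\subseteq V$, possibly empty, of spins pinned to the identity. Expectations are given by
$$
\langle F\rangle=\frac1{\mathcal Z}\int F(h)\,e^{H_J(h)}\,W(h)\prod_{u\notin V_0}dh_u\prod_{u\in V_0}\delta_I(dh_u), \tag{2.2}
$$
and the normalized two-point function is
$$
\tau(x,y)=N^{-1}\langle\operatorname{Re}\operatorname{tr}(h_x^*h_y)\rangle\le1 .
$$
The basic case is $W=1$. More generally, $W$ may be the exponential of a polynomial with nonnegative coefficients in the functions $\operatorname{Re}\chi(h_u^*h_v)$ and $\operatorname{Re}\chi(h_u)$, where $\chi$ ranges over characters of $G$. This covers external fields, interactions in other representations, and many-spin interactions.

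### 2.2 The synchronization model

Give an unknown $g\in G^V$ the Haar prior, and observe $X=s(g)+Z$, that is,
$$
X_e=\sqrt{J_e}\,g_u^*g_v+Z_e, \tag{2.3}
$$
with independent standard Gaussian matrices $Z_e$. Since $|s|$ is constant, a posterior sample $g'$ has density proportional to $e^{X\cdot s(g')}$. Given $(g,X)$, the relative configuration $h=g'g^{-1}$ therefore has density proportional to
$$
\exp\Big\{\sum_{e=(u,v)}\Omega_e\cdot(h_u^*h_v)\Big\},\qquad \Omega_e=J_eI+\sqrt{J_e}\,g_uZ_eg_v^*. \tag{2.4}
$$
The matrices $g_uZ_eg_v^*$ are again independent and standard, and they are independent of $g$. The disordered system (2.4) is the model on the *Gaussian Nishimori line*. We denote its quenched expectation by $\langle\cdot\rangle^{\mathrm{Nish}}_J$. Replacing each $\Omega_e$ by its mean gives back (1.1).

### 2.3 The correlation inequality

The comparison does not use the product structure of $G^V$, so we state it for a general group.

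**Theorem 1.** *Let $\Gamma$ be a compact metrizable group with an admissible weight $W$. Let $s:\Gamma\to\mathbb R^m$ and $f:\Gamma\to\mathbb R^k$ be continuous maps such that*
$$
s(g)\cdot s(g')=\psi(g'g^{-1}),\qquad f(g)\cdot f(g')=\varphi(g'g^{-1})
$$
*for some functions $\psi,\varphi$. Let $X=s(g)+Z$, where $g$ is Haar distributed and $Z\sim\nu$ is independent of $g$. Then*
$$
\frac{\int\varphi\, e^{\psi}\,W\,dh}{\int e^\psi\, W\,dh}\ \ge\ \mathbb E\big|\mathbb E[f(g)\mid X]\big|^2=\varphi(1)-\min_T\mathbb E|f(g)-T(X)|^2, \tag{2.5}
$$
*where the minimum is over all measurable estimators.*

**Corollary 2.** *Let $\varphi$ be a function on $G^V$ of the form allowed in Theorem 1, for example $\varphi(h)=\operatorname{Re}\chi(h_x^*h_y)$. In model (2.2), for all couplings $0\le J'\le J$,*
$$
\langle\varphi\rangle\ \ge\ \mathbb E\langle\varphi\rangle^{\mathrm{Nish}}_{J'}\ \ge\ 0 .
$$

This plays the role of the Messager–Miracle-Solé–Pfister inequality. Theirs is abelian and holds for each realization of a phase disorder, while ours holds for all groups after averaging over a Gaussian disorder. The freedom in $J'$, $W$ and $V_0$ is our substitute for Ginibre's inequality: a bound obtained from Corollary 2 survives the addition of ferromagnetic interactions.

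The positivity behind the proof exchanges two copies of the whole system and needs no symmetry of the graph. In that respect it resembles the spin reflection positivity of Lieb (1989).

## 3 Long-range order

We now apply Theorem 1 to explicit estimators. Unless stated otherwise, $G$, $W$ and $V_0$ are arbitrary, and the constants do not depend on them.

### 3.1 Order via random paths

All paths are self-avoiding, and $\gamma\cap\gamma'$ denotes the set of unoriented edges common to $\gamma$ and $\gamma'$.

**Definition 3.** Let $\mu$ be a probability measure on paths from $x$ to $y\ne x$ that use only pairs with $J_e>0$. Its *energy* is
$$
\mathcal E(\mu)=\sum_{\gamma,\gamma'}\mu(\gamma)\mu(\gamma')\prod_{e\in\gamma\cap\gamma'}\Big(1+\frac{2N}{J_e}\Big).
$$

**Theorem 4.** *In model (2.2), $\tau(x,y)\ge1/\mathcal E(\mu)$ for every such $\mu$.*

For $G=U(N)$ on a single edge, with $W=1$ and no pinning, the bound is $J/(J+2N)$, while $\tau=J/(2N)+O(J^2)$ as $J\to0$. Thus the constant $2N$ cannot be lowered.

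On an infinite graph, let $\langle\cdot\rangle_\Delta^I$ denote the model (1.1) with all spins outside the finite set $\Delta$ equal to $I$. The hypothesis in part (ii) below is the exponential intersection tails property of Benjamini, Pemantle and Peres (1998).

**Corollary 5.** *Let $\gamma,\gamma'$ be independent with law $\mu$, and let $a,\beta>0$.*

*(i) In the setting of Theorem 4, if $J_e\ge\beta$ on all edges used by $\mu$ and $\mathbb Ee^{a|\gamma\cap\gamma'|}\le2$, then $\tau(x,y)\ge1-2N/(a\beta)$.*

*(ii) Suppose instead that $\mu$ is a law on infinite paths from a vertex $o$ of a locally finite graph, with $\mathbb Ee^{a|\gamma\cap\gamma'|}<\infty$. There is $C=C(\mu)$ such that, for all edge couplings $J_e\ge\beta$ and all finite $\Delta\ni o$,*
$$
N^{-1}\langle\operatorname{Re}\operatorname{tr}h_o\rangle^I_\Delta\ge1-CN/\beta .
$$

### 3.2 Order on lattices with arbitrary couplings

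Our hypothesis on a lattice is only a lower bound on some of the couplings.

**Condition 6 (Coupling constraints).** The set $V$ contains a cube $\Lambda\subset\mathbb Z^d$, and one of the following holds for some $\beta>0$.

(i) $d\ge3$, and $J_{uv}\ge\beta$ for all nearest neighbors $u,v\in\Lambda$.

(ii) $d\ge1$, $0<\alpha<d$, and $J_{uv}\ge\beta|u-v|^{-d-\alpha}$ for all distinct $u,v\in\Lambda$. For convenience, the number of sites on a side of $\Lambda$ is a power of $24$ in this case.

**Theorem 7.** *Under Condition 6,*
$$
\tau(x,y)\ge1-\frac{CN}{\beta}\qquad\text{for all }x,y\in\Lambda,
$$
*where $C$ depends only on $d$ in case (i), and only on $d$ and $\alpha$ in case (ii).*

No upper bound, periodicity or decay is imposed on $J$, and $x,y$ may lie on the boundary of the cube. The threshold $\alpha=d$ is the natural one for $d\le2$, since couplings of order $|u-v|^{-d-\alpha}$ with $\alpha>d$ cannot break a connected symmetry group there (see Georgii, 2011, Chapters 8 and 9).

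**Corollary 8.** *Let $J\ge0$ be couplings on $\mathbb Z^d$ with $\sum_vJ_{uv}<\infty$ for each $u$, and suppose that the lower bound in Condition 6(i) or (ii) holds on all of $\mathbb Z^d$. Then there is a Gibbs state with $N^{-1}\langle\operatorname{Re}\operatorname{tr}h_x\rangle\ge1-CN/\beta$ for all $x$. If $\beta>CN$ and $G$ fixes no nonzero vector, this state is not invariant under the symmetry $(h_u)\mapsto(kh_u)$, $k\in G$.*

The assumption on fixed vectors is harmless for nontrivial $G$, because removing the fixed subspace changes $H_J$ only by a constant.

#### A remark on the rate

The joint dependence on $N$ and $\beta$ in Theorem 7 is optimal, as the following standard integration by parts bound shows.

**Proposition 9.** *Let $G=U(N)$, $W=1$ and $V_0=\emptyset$. For $x\ne y$,*
$$
N\,\tau(x,y)^2\le2\big(1-\tau(x,y)\big)\sum_vJ_{xv}.
$$

In particular, $1-\tau\ge N\tau^2/(4d\beta)$ for nearest-neighbor couplings equal to $\beta$.

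### 3.3 Order on percolation clusters via renormalization

Let $\omega$ be Bernoulli bond percolation on $\mathbb Z^d$ with parameter $p>p_c(d)$, and let $\mathcal C_\infty$ be its infinite cluster. We need two classical results, both also presented in Grimmett (1999, Section 7.4).

**Theorem 10 (Penrose and Pisztora, 1996).** *Let $d\ge3$ and $p>p_c(d)$. With probability tending to one as $m\to\infty$, the restriction of $\omega$ to $[-4m,4m]^d$ has at most one open cluster of diameter at least $m$.*

**Theorem 11 (Liggett, Schonmann and Stacey, 1997).** *Given $d,k\ge1$ and $\rho<1$, there is $\rho'<1$ such that every $k$-dependent $\{0,1\}$-valued field on $\mathbb Z^d$ with marginals at least $\rho'$ can be coupled so as to dominate an i.i.d. Bernoulli$(\rho)$ field.*

With them we extend the long-range order theorem of Dario and Garban (2023) for bond dilution from the circle to all compact matrix groups.

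**Theorem 12.** *Let $d\ge3$, $p>p_c(d)$ and $0<\delta<1$. There is $b=b(d,p,\delta)$ with the following property. If $\beta\ge bN$ and $x,y\in\mathbb Z^d$, then in every sufficiently large box $V=[-n,n]^d\cap\mathbb Z^d$ the model with couplings $J=\beta\omega$ satisfies*
$$
\mathbb E_p\big[(1-\tau(x,y))\,\mathbf 1\{x,y\in\mathcal C_\infty\}\big]\le\delta .
$$

Since $\tau\ge0$, Harris's inequality gives $\mathbb E_p\tau(x,y)\ge\mathbb P_p(0\in\mathcal C_\infty)^2-\delta$, uniformly in $x$ and $y$. Thus the diluted model orders at low temperature for every $p>p_c(d)$.

## 4 Conclusion

We have shown that the correlations of a group-valued ferromagnet dominate the overlaps of a Bayesian posterior. As a result, principal chiral models order at low temperature under inhomogeneous couplings, under dilution down to the percolation threshold, and under additional positive definite interactions. The estimates are uniform over closed subgroups of $U(N)$ at fixed $\beta/N$.

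The method has limits. It needs the spin space to be a group, so it does not cover the sphere $S^2$ of the Heisenberg model. It gives a lower bound that is monotone in the couplings, but not monotonicity of the correlations themselves. It also does not treat disorder strengths intermediate between the Nishimori line and the pure model.

## A Proofs of the correlation inequalities

### Proof of Theorem 1

*Two copies of the system.* Put $\mathcal Z=\int e^\psi W\,dh>0$, and let $(g,g')$ have the law
$$
\pi(dg,dg')=\mathcal Z^{-1}e^{s(g)\cdot s(g')}\,W(g'g^{-1})\,dg\,dg'.
$$
By invariance of Haar measure, $\pi$ is a probability measure, both of its marginals are Haar, and $g'g^{-1}$ has density $e^\psi W/\mathcal Z$. The left side of (2.5) is therefore $\mathbb E[f(g)\cdot f(g')]$.

Take a single $Z\sim\nu$, independent of the pair, and set
$$
X=s(g)+Z,\qquad X'=s(g')+Z.
$$
Both $(g,X)$ and $(g',X')$ have the law of the signal and observation in the statement.

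*A positive kernel.* Let $T(x)=\mathbb E[f(g)\mid X=x]$. By Bayes' formula, $T$ is bounded and continuous. Define $v_g\in L^2(\nu;\mathbb R^k)$ by
$$
v_g(z)=L_{s(g)}(z)\,\big[f(g)-T(z-s(g))\big].
$$
The term $L_a\,T(\cdot-a)$ is the Wick product of $T$ with $L_a$ (see Janson, 1997), although we only need its explicit form. By (1.2), for fixed $g,g'$,
$$
\int v_g\cdot v_{g'}\,d\nu=e^{s(g)\cdot s(g')}\,\mathbb E_Z\Big[\big(f(g)-T(Z+s(g'))\big)\cdot\big(f(g')-T(Z+s(g))\big)\Big].
$$
This is a Gram kernel, and it is continuous by dominated convergence. Its product with $W(g'g^{-1})$ is continuous and positive semidefinite, and so has nonnegative integral against $dg\,dg'$. Dividing by $\mathcal Z$,
$$
\mathbb E\big[(f(g)-T(X'))\cdot(f(g')-T(X))\big]\ge0. \tag{A.1}
$$

*Expanding the product.* In each cross term of (A.1), a signal is paired with its own observation. Hence
$$
\mathbb E[f(g)\cdot T(X)]=\mathbb E[f(g')\cdot T(X')]=\mathbb E|T(X)|^2.
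$$
Cauchy–Schwarz gives $\mathbb E[T(X)\cdot T(X')]\le\mathbb E|T(X)|^2$. Therefore
$$
\mathbb E[f(g)\cdot f(g')]\ge2\,\mathbb E|T(X)|^2-\mathbb E[T(X)\cdot T(X')]\ge\mathbb E|T(X)|^2 .
$$
The equality in (2.5) holds because $|f|^2=\varphi(1)$ and the posterior mean minimizes the mean squared error. $\square$

### Proof of Corollary 2

*Pinned spins.* Apply Theorem 1 with $\Gamma=G^V$, the map $s$ in (2.1), and the admissible weight
$$
W_\lambda(h)=W(h)\exp\Big\{\lambda\sum_{u\in V_0}\operatorname{Re}\operatorname{tr}h_u\Big\},\qquad\lambda>0.
$$
As $\lambda\to\infty$, the probability measure on $G$ with density proportional to $e^{\lambda\operatorname{Re}\operatorname{tr}h}$ converges weakly to $\delta_I$. The limiting normalization in (2.2) is positive, because $W$ is continuous and $W(1)=\max W>0$. The right side of (2.5) does not involve $\lambda$, so in model (2.2)
$$
\langle\varphi\rangle\ge\mathbb E\big|\mathbb E[f(g)\mid X]\big|^2=\varphi(1)-\min_T\mathbb E|f(g)-T(X)|^2. \tag{A.2}
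$$

*The Nishimori identity.* If $g'$ is now a posterior sample, the middle term of (A.2) equals $\mathbb E[f(g)\cdot f(g')]=\mathbb E\varphi(g'g^{-1})$. By (2.4) this is $\mathbb E\langle\varphi\rangle_J^{\mathrm{Nish}}$, which proves the claim for $J'=J$. For $J'\le J$, write the weight in (2.2) as $e^{H_{J'}}\,(e^{H_{J-J'}}W)$ and note that the second factor is admissible. $\square$

### Proof of Theorem 4

*The estimator.* We use the path average of Abbe et al. (2018). For $e=(u,v)$ with $J_e>0$, set
$$
Y_{uv}=X_e/\sqrt{J_e},\qquad \xi_{uv}=g_uZ_eg_v^*/\sqrt{J_e},\qquad Y_{vu}=Y_{uv}^*,\qquad \xi_{vu}=\xi_{uv}^*.
$$
In either orientation, $Y_{uv}=g_u^*(I+\xi_{uv})g_v$. The matrices $\xi$ on distinct edges are independent and centered, with $\mathbb E\xi_{uv}\xi_{uv}^*=(2N/J_e)I$.

The ordered product of the $Y_{uv}$ along a path $\gamma$ from $x$ to $y$ is $Y_\gamma=g_x^*M_\gamma g_y$, where $M_\gamma$ is the ordered product of the matrices $I+\xi_{uv}$. Let
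$$
T=\sum_\gamma\mu(\gamma)Y_\gamma,\qquad f(g)=g_x^*g_y,
$$
so that $\varphi(h)=\operatorname{Re}\operatorname{tr}(h_x^*h_y)$. No path repeats an edge, so $\mathbb EM_\gamma=I$ and $\mathbb E[f(g)\cdot T]=N$.

*The second moment.* Expand $M_\gamma=\sum_{S\subseteq\gamma}\xi_{\gamma,S}$, where $\xi_{\gamma,S}$ is the product of the $\xi$ over the edge set $S$, in the order and orientation of $\gamma$. If $S\ne S'$, then $\xi_{\gamma,S}\cdot\xi_{\gamma',S'}$ is real-linear in some centered matrix independent of the other factors, so it has mean zero. Integrating the factors one at a time gives
$$
\mathbb E|\xi_{\gamma,S}|^2=N\prod_{e\in S}\frac{2N}{J_e}.
$$
By Cauchy–Schwarz, the same quantity bounds $\mathbb E[\xi_{\gamma,S}\cdot\xi_{\gamma',S}]$, whatever the two orders and orientations. Summing over $S\subseteq\gamma\cap\gamma'$, and then over $\gamma,\gamma'$, we obtain $\mathbb E|T|^2\le N\mathcal E(\mu)$.

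*Shrinkage.* With $c=1/\mathcal E(\mu)$,
$$
\mathbb E|f(g)-cT|^2\le N-2cN+c^2N\mathcal E(\mu)=N-N/\mathcal E(\mu).
$$
Since $\varphi(1)=N$, the result follows from (A.2). $\square$

### Proof of Corollary 5

For (i), put $t=2N/\beta$. If $t\le a$, Jensen's inequality gives $\mathcal E(\mu)\le\mathbb Ee^{t|\gamma\cap\gamma'|}\le2^{t/a}$, and hence $\tau\ge2^{-t/a}\ge1-t/a$. If $t>a$, the claim follows from $\tau\ge0$.

For (ii), decrease $a$ until $\mathbb Ee^{a(|\gamma\cap\gamma'|+1)}\le2$, which is possible by dominated convergence. Let $V$ consist of $\Delta$, its outer vertex boundary, and a new vertex $y$. Pin all spins outside $\Delta$, and join $y$ to each boundary vertex with coupling $\beta$. These new edges do not affect the model. Stop each path on its first exit from $\Delta$ and append the edge to $y$. Two such paths have at most $|\gamma\cap\gamma'|+1$ common edges. Part (i) now applies to $\tau(o,y)=N^{-1}\langle\operatorname{Re}\operatorname{tr}h_o\rangle_\Delta^I$. $\square$

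## B Proofs of long-range order

### B.1 Order on lattices with arbitrary couplings

For paths $\gamma,\gamma'$ in $\mathbb Z^d$, let $I_r(\gamma,\gamma')$ be the number of vertices of $\gamma$ within distance $r$ of a vertex of $\gamma'$. The next lemma is a version of the theorem of Benjamini, Pemantle and Peres (1998), with both endpoints prescribed and with the path confined to a cube. We give a full proof, superposing independent fluctuations at all scales in the manner of Häggström and Mossel (1998).

**Lemma B.1.** *For $d\ge3$ and each integer $r\ge0$ there is $a=a(d,r)>0$ with the following property. For any distinct $x,y$ in $\Lambda=\{0,\dots,L\}^d$, there is a law on nearest-neighbor paths in $\Lambda$ from $x$ to $y$ such that two independent samples satisfy $\mathbb Ee^{aI_r}\le2$.*

*Proof. Construction.* By the symmetries of the cube, assume that $n:=y_1-x_1=|x-y|$. For integers $k\ge0$ and $j\ge1$ with $(j+1)2^k\le n$, define the tent function
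$$
\theta_{k,j}(t)=2^{-k/4}\big(2^k-|t-j2^k|\big)_+ .
$$
For $i=2,\dots,d$, let
$$
F_i(t)=x_i+\frac tn(y_i-x_i)+\sum_{k,j}U^i_{k,j}\,\theta_{k,j}(t),
$$
with independent coefficients $U^i_{k,j}$ uniform on $[0,1]$. Then $F_i(0)=x_i$ and $F_i(n)=y_i$. Between consecutive integers at most two tents of each scale are nonzero, so
$$
|F_i(t+1)-F_i(t)|\le1+2\sum_{k\ge0}2^{-k/4}<14.
$$

Let $\Phi(z)=\operatorname{dist}(z,2L\mathbb Z)$. This is a 1-Lipschitz map onto $[0,L]$ which fixes that interval. Put $Q(t)=(\lfloor\Phi(F_i(t))\rfloor)_{i=2}^d$, so that $|Q(t+1)-Q(t)|\le14$.

For $t=0,\dots,n-1$, the path goes from $(x_1+t,Q(t))$ to $(x_1+t,Q(t+1))$, adjusting the coordinates monotonically and one at a time. It then takes one step in the first direction. The result is a self-avoiding path in $\Lambda$ from $x$ to $y$. In layer $t$, where the first coordinate is $x_1+t$, it has at most $14d$ vertices, all within distance $14$ of $(x_1+t,Q(t))$.

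*Meeting times.* Let $Q'$ describe an independent copy $\gamma'$, and put $D=28+15r$. Call $t\in\{0,\dots,n\}$ a meeting time if $|Q(t)-Q'(t)|\le D$, and let $M$ be the number of meeting times. If a vertex of $\gamma$ in layer $t$ is within distance $r$ of a vertex of $\gamma'$ in layer $t'$, then $|t-t'|\le r$ and
$$
|Q(t)-Q'(t)|\le14+r+14+14r=D.
$$
Hence $I_r\le14dM$.

Fix $0\le t_1<\dots<t_m\le n$. Put $t_0=-1$ and $\ell_i=\min(t_i-t_{i-1},\,n+1-t_i)$. We claim that
$$
\mathbb P(t_1,\dots,t_m\text{ are meeting times})\le\prod_{i=1}^mc\,\ell_i^{-3/2},\qquad c=400(2D+1)^2. \tag{B.1}
$$

Indices with $\ell_i<4$ may be ignored, since their factors exceed one. For each other $i$, choose $k$ with $2^{k+2}\le\ell_i<2^{k+3}$, and then $j$ with $|t_i-j2^k|\le2^{k-1}$. The support of $\theta_{k,j}$ lies within distance $3\ell_i/8$ of $t_i$. It is therefore contained in $[0,n]$, so this tent occurs in the sum, and it lies to the right of $t_{i-1}$. Moreover,
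$$
\ell_i^{3/4}/10\le2^{3k/4-1}\le\theta_{k,j}(t_i)\le L .
$$
Each chosen tent is positive at its own time and vanishes at all earlier ones. In particular, the chosen tents are distinct.

Condition on $\gamma'$ and on the coefficients of all other tents, and reveal the coefficients of the chosen tents in increasing order of $i$. The value $Q(t_i)$ does not depend on coefficients revealed after step $i$. Given the previous steps, $F_2(t_i)$ and $F_3(t_i)$ are independent and uniform on intervals of length $\theta_{k,j}(t_i)\le L$. On such an interval, $\Phi$ consists of at most two isometric pieces. A meeting confines each of $\Phi(F_2(t_i))$ and $\Phi(F_3(t_i))$ to an interval of length $2D+1$. Its conditional probability is thus at most
$$
\Big(\frac{2(2D+1)}{\theta_{k,j}(t_i)}\Big)^2\le c\,\ell_i^{-3/2},
$$
which proves (B.1).

*Summation.* For fixed $t_{i-1}$ we have $\sum_{t_i}\ell_i^{-3/2}\le2\sum_{\ell\ge1}\ell^{-3/2}<6$. Summing (B.1) over $t_m$, then over $t_{m-1}$, and so on, gives $\mathbb E\binom Mm\le(6c)^m$. Consequently
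$$
\mathbb E\Big(1+\frac1{12c}\Big)^M\le\sum_{m\ge0}2^{-m}=2,
$$
and we may take $a=(14d)^{-1}\log(1+1/(12c))$. $\square$

### Proof of Theorem 7

In case (i), combine Lemma B.1 with Corollary 5(i), using $|\gamma\cap\gamma'|\le I_0$. For case (ii) we use a hierarchy of blocks as in Dyson (1969).

*Hierarchical paths.* Let $\Lambda$ have side $24^K$, and put $q=24^d$. Subdivide it repeatedly, so that each block of level $k$ has side $24^k$ and consists of $q$ sub-blocks of level $k-1$. For $u,v$ in a block of level $k$, define a random path $P_k(u,v)$ in that block as follows.

- If $k=0$, the path has no edges.
- If $u,v$ lie in the same sub-block, use $P_{k-1}(u,v)$.
- Otherwise, choose $\bar u$ and $\bar v$ independently and uniformly in the sub-blocks of $u$ and $v$. Concatenate $P_{k-1}(u,\bar u)$, the edge $\{\bar u,\bar v\}$, and $P_{k-1}(\bar v,v)$, using independent randomness for the two pieces.

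The path is self-avoiding, and the law of its edge set is symmetric in $u$ and $v$.

The level of an edge is that of the smallest block containing both of its endpoints. An edge of level $k$ has $2N/J_e\le\varepsilon\,24^{k(d+\alpha)}$, where $\varepsilon=2N/\beta$. Give it the weight $1+\varepsilon\,24^{k(d+\alpha)}$, and let $\Pi$ be the product of the weights of the edges common to two independent paths in the same block of level $k$. Define:

- $A_k$, the maximum of $\mathbb E\Pi$ over all choices of the four endpoints;
- $B_k$, the maximum when each path has one prescribed endpoint and one independent uniform endpoint;
- $C_k$, the value when all four endpoints are independent and uniform.

Then $1\le C_k\le B_k\le A_k$, and all three equal $1$ for $k=0$. The law of $P_K(x,y)$ has energy at most $A_K$.

*Recursive bounds.* Let $\Pi^\circ$ be the part of $\Pi$ coming from edges of level below $k$. For any endpoints, the two paths share an edge of level $k$ with probability at most $q^{-2(k-1)}$. Given their edges of that level, the mean of $\Pi^\circ$ is at most $A_{k-1}^2$. Thus in all three cases
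$$
\mathbb E\Pi\le\mathbb E\Pi^\circ+\varepsilon_kA_{k-1}^2,\qquad \varepsilon_k=\varepsilon q^2\,24^{-k(d-\alpha)} .
$$
To bound $\mathbb E\Pi^\circ$, condition on the sub-blocks containing the endpoints. The pieces of the paths are then independent.

Suppose all endpoints are prescribed. If either path has only one piece, then $\mathbb E\Pi^\circ\le A_{k-1}$. Otherwise every piece has one uniform endpoint, and $\mathbb E\Pi^\circ\le B_{k-1}^2$.

Suppose each path has one prescribed endpoint. Its first piece then has one prescribed and one uniform endpoint, and its second piece, if present, has two uniform endpoints. If the prescribed endpoints lie in the same sub-block, the second pieces share a sub-block with probability at most $1/q$, so
$$
\mathbb E\Pi^\circ\le B_{k-1}\big(1+(C_{k-1}-1)/q\big).
$$
If they lie in different sub-blocks, the paths visit a common sub-block with probability at most $3/q$, so $\mathbb E\Pi^\circ\le1+3(B_{k-1}^2-1)/q$.

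Finally, suppose all endpoints are uniform. Then every piece has independent uniform endpoints, and a common sub-block occurs with probability at most $4/q$. Hence $\mathbb E\Pi^\circ\le1+4(C_{k-1}^2-1)/q$.

*Solving the recursion.* Write $a_k=A_k-1$, $b_k=B_k-1$ and $c_k=C_k-1$. As long as $A_{k-1}\le2$, the preceding bounds and $q\ge24$ give
$$
c_k\le\tfrac12c_{k-1}+4\varepsilon_k,\qquad b_k\le b_{k-1}+\tfrac12c_{k-1}+4\varepsilon_k,\qquad a_k\le\max(a_{k-1},3b_{k-1})+4\varepsilon_k .
$$
Let $\sigma=\sum_{k\ge1}\varepsilon_k=\varepsilon q^2/(24^{d-\alpha}-1)$. If these recursions hold up to level $k$, they imply successively
$$
\sum_{j\le k}c_j\le8\sigma,\qquad \max_{j\le k}b_j\le8\sigma,\qquad a_k\le24\sigma+4\sum_{j\le k}\varepsilon_j\le28\sigma .
$$
When $28\sigma\le1$, induction therefore gives $A_k\le1+28\sigma\le2$ for all $k$, and Theorem 4 yields $\tau(x,y)\ge1-28\sigma$. When $28\sigma>1$, the same bound follows from $\tau\ge0$. This proves the result with $C=56q^2/(24^{d-\alpha}-1)$. $\square$

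### Proof of Corollary 8

Given a finite $\Delta\ni x$, choose a cube $V=\Lambda$ strictly containing $\Delta$, with side a power of $24$. The state $\langle\cdot\rangle_\Delta^I$ is model (2.2) with $V_0=V\setminus\Delta$ and the admissible weight
$$
W(h)=\exp\Big\{\sum_{u\in\Delta}\sum_{v\notin V}J_{uv}\operatorname{Re}\operatorname{tr}h_u\Big\}.
$$
Theorem 7, with $y\in V_0$, gives the stated bound in this state. By compactness these states have a weak limit point as $\Delta\uparrow\mathbb Z^d$. It satisfies the same bound, and it is a Gibbs state because the interaction is continuous and absolutely summable at each site.

If $G$ fixes no nonzero vector, then $\int_Gk\,dk=0$, so every invariant state has $\langle h_x\rangle=0$. This is incompatible with the bound when $\beta>CN$. $\square$

### Proof of Proposition 9

Let $(E_j)$ be an orthonormal basis of the skew-Hermitian matrices, so that $\sum_jE_j^2=-NI$. Let $D_j$ denote differentiation along $h_x\mapsto h_xe^{tE_j}$. Invariance of Haar measure gives $\langle D_jF\rangle=-\langle F\,D_jH_J\rangle$ for smooth $F$.

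Put $U=h_y^*h_x$ and $F=N^{-1}\operatorname{Re}\operatorname{tr}U$. Then $\sum_jD_j^2F=-NF$. Since $\operatorname{Re}\operatorname{tr}E_j=0$, Bessel's inequality gives
$$
\sum_j(D_jF)^2\le N^{-2}|U-I|^2=2(1-F)/N.
$$
Integration by parts also gives
$$
\sum_j\langle(D_jH_J)^2\rangle=-\sum_j\langle D_j^2H_J\rangle\le N^2\sum_vJ_{xv},\qquad N\tau(x,y)=\sum_j\langle D_jF\,D_jH_J\rangle .
$$
The claim follows by applying Cauchy–Schwarz to the last identity. $\square$

### B.2 Order on percolation clusters via renormalization

The argument combines a block renormalization, as in Dario and Garban (2023), with the second moment method of Benjamini, Pemantle and Peres (1998).

### Proof of Theorem 12

*Good blocks.* For $z\in\mathbb Z^d$ and an integer $m\ge1$, let $\Lambda_z(r)=mz+[-r,r]^d$. A vertex of $\Lambda_z(m)$ is an *anchor* of $z$ if an open path in $\Lambda_z(2m)$ joins it to the boundary of that box. Every vertex of $\mathcal C_\infty\cap\Lambda_z(m)$ is an anchor of $z$.

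Call $z$ *good* if it has an anchor and the restriction of $\omega$ to $\Lambda_z(4m)$ has at most one cluster of diameter at least $m$. If $z$ is good and $z'$ is a nearest neighbor of $z$, then any anchors of $z$ and $z'$ are joined by an open path in $\Lambda_z(4m)$. Indeed, both belong to clusters of that box with diameter at least $m$.

The good sites form an $8$-dependent field. Their density tends to one as $m\to\infty$, by Theorem 10 and the almost sure existence of $\mathcal C_\infty$. Let $a=a(d,8)$ be the constant of Lemma B.1, and put $\rho=e^{-a\delta/2}$. By Theorem 11 we can fix $m=m(d,p,\delta)$ and couple $\omega$ with i.i.d. Bernoulli$(\rho)$ variables $\eta_z$, so that $z$ is good whenever $\eta_z=1$. Set
$$
\kappa=d(8m+1)^d,\qquad b=\frac{4\kappa}{a\delta}.
$$

*From block paths to open paths.* We may assume $x\ne y$. Every vertex lies in at least two of the boxes $\Lambda_z(m)$, so we can choose $z_x\ne z_y$ with $x\in\Lambda_{z_x}(m)$ and $y\in\Lambda_{z_y}(m)$. Let $\mu$ be the law given by Lemma B.1, with $r=8$, in a cube containing $z_x$ and $z_y$. Take $V$ large enough to contain the lattice points of $\Lambda_z(4m)$ for all $z$ in that cube.

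Suppose that $x,y\in\mathcal C_\infty$, and let $\gamma$ be a path in the support of $\mu$ on which $\eta=1$. Choose an anchor for each site of $\gamma$, taking $x$ and $y$ at its ends. Join consecutive anchors as above and erase loops. This gives an open self-avoiding path $\hat\gamma$ from $x$ to $y$, each of whose edges lies in $\Lambda_z(4m)$ for some $z\in\gamma$. Each such box has at most $\kappa$ edges, and two of them meet only if their indices are within distance $8$. Therefore
$$
|\hat\gamma\cap\hat\gamma'|\le\kappa I_8(\gamma,\gamma').
$$

*Averaging over the environment.* For every realization of $\eta$, define $w(\gamma)=\prod_{z\in\gamma}(\eta_z/\rho)$ and
$$
S=\sum_\gamma\mu(\gamma)w(\gamma),\qquad R=\sum_{\gamma,\gamma'}\mu(\gamma)\mu(\gamma')\,w(\gamma)w(\gamma')\,e^{2N\kappa I_8(\gamma,\gamma')/\beta}.
$$
Interpret $S^2/R$ as $0$ when $S=0$; it always lies in $[0,1]$. If $x,y\in\mathcal C_\infty$ and $S>0$, the image of the probability measure $w\mu/S$ under $\gamma\mapsto\hat\gamma$ has energy at most $R/S^2$. By Theorem 4 and $\tau\ge0$, we have in all cases
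$$
(1-\tau(x,y))\,\mathbf 1\{x,y\in\mathcal C_\infty\}\le1-S^2/R. \tag{B.2}
$$

Now $\mathbb ES=1$ and $\mathbb E[w(\gamma)w(\gamma')]=\rho^{-I_0}\le e^{a\delta I_8/2}$. For $\beta\ge bN$ we also have $2N\kappa/\beta\le a\delta/2$. Lemma B.1 and Jensen's inequality thus give
$$
\mathbb ER\le\sum_{\gamma,\gamma'}\mu(\gamma)\mu(\gamma')e^{a\delta I_8(\gamma,\gamma')}\le2^\delta .
$$
By Cauchy–Schwarz, $\mathbb E[S^2/R]\ge(\mathbb ES)^2/\mathbb ER\ge2^{-\delta}\ge1-\delta$. Taking expectations in (B.2) completes the proof. $\square$
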